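\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{corollaryalph}[theoremalph]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}{Question}
\newtheorem*{Notation}{Notation}

\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\TT{\mathbb T}\def\AAA{\mathbb A}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cS{\mathcal S}
\def\cZ{\mathcal Z}\def\cC{\mathcal C}\def\cQ{\mathcal Q}
\def\fg{\mathfrak g}\def\fh{\mathfrak h}\def\fk{\mathfrak k}
\def\fv{\mathfrak v}\def\ff{\mathfrak f}
\def\bw{\mathbf w}\def\bs{\mathbf s}\def\bc{\mathbf c}\def\ba{\mathbf a}
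\def\e{\varepsilon}\def\wh{\widehat}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title{Higher rank symmetries of fibered partially hyperbolic systems:
accessibility implies rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider smooth $\ZZ^k$-actions containing one partially hyperbolic
diffeomorphism that is fibered over a nilmanifold, with no rank-one factor on
the base. We show that if this diffeomorphism is bunched and accessible, then
the manifold is a nilmanifold and the action is smoothly conjugate to an affine
action. The center may have any dimension, and no invariant volume is assumed.
\end{abstract}

\section{Introduction}

Let $M$ be a closed connected $C^\infty$ manifold and let
$\alpha:\ZZ^k\to\diff^\infty(M)$ be an action. The \emph{global rigidity
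problem} asks when some hyperbolicity forces $\alpha$ to be algebraic. Our
algebraic models live on \emph{nilmanifolds} $N=\Gamma\backslash H$, where $H$
is a simply connected nilpotent Lie group and $\Gamma$ is a lattice. A
diffeomorphism $A$ of $N$ is \emph{affine} if $A(pg)=A(p)L(g)$ for some
$L\in\Aut(H)$, called its \emph{linear part}. An affine $\ZZ^k$-action on $N$
has a \emph{rank-one factor} if some finite index subgroup of $\ZZ^k$ descends
to a non-trivial quotient of the torus $\Gamma\backslash H/[H,H]$, and its
linear parts there form a cyclic group.

For actions on nilmanifolds that contain an Anosov diffeomorphism, the problem
was solved by Rodriguez Hertz and Wang \cite{RHW}, after Fisher, Kalinin and
Spatzier \cite{FKS}: if the linearization has no rank-one factor, then the
action is smoothly conjugate to an affine one. Their starting point is the
topological conjugacy of Franks and Manning. No such conjugacy is available
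for the next class of systems.

We call $f\in\diff^\infty(M)$ \emph{partially hyperbolic} if there are a
continuous $Df$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into non-zero
bundles and constants $C\ge1$, $0\le b_s<a_s$ and $0\le b_u<a_u$ such that, for
$n\ge0$,
\begin{itemize}
\item $\|Df^n|_{E^s}\|\le Ce^{-a_sn}$ and $\|Df^{-n}|_{E^u}\|\le Ce^{-a_un}$;
\item $\|Df^{-n}|_{E^c}\|\le Ce^{b_sn}$ and $\|Df^{n}|_{E^c}\|\le Ce^{b_un}$.
\end{itemize}
This is the absolute notion, as in \cite{Sa}. The bundles $E^s,E^u$ are tangent
to foliations $W^s,W^u$. The \emph{accessibility class} of a point is the
smallest union of $W^s$-leaves that contains it and is also a union of
$W^u$-leaves. If this class is $M$, then $f$ is \emph{accessible}.

Rigidity of affine partially hyperbolic actions under small perturbations is
proved in \cite{DK,Wan}. The global results in \cite{DX,DSVX} need many
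partially hyperbolic elements and an invariant volume. Actions with a single
partially hyperbolic element arise in the study of centralizers
\cite{DWX,DWWX}. Here the closest result is due to Sandfeldt \cite{Sa}, who
asked when partially hyperbolic $\ZZ^k$-actions on nilmanifolds are affine. He
proved rigidity on products of Heisenberg nilmanifolds and tori, when the
center is one-dimensional and the strong leaves are quasi-isometric. He
mentions higher step nilmanifolds with one-dimensional center as work in
progress \cite[Remark 3]{Sa}. His construction of the conjugacy uses that the
center leaves are circles.

\medskip

We settle the global rigidity problem for accessible systems in the following
class, with center of any dimension. Put $c=\dim E^c$.
\begin{itemize}
\item $f$ is \emph{fibered} over a nilmanifold $N$ if there are an affine
Anosov diffeomorphism $A$ of $N$ and a continuous fiber bundle $h:M\to N$, with
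$h\circ f=A\circ h$, whose fibers are connected $C^1$ submanifolds tangent to
$E^c$.
\item $f$ is \emph{bunched} if $c=1$, or if the constants can be chosen with
$$c\cdot\max(b_s,b_u)<\min(a_s,a_u).$$
\end{itemize}
By \cite[Theorems 7.1 and 7.2]{HPS}, both properties hold for all $C^1$-small
perturbations of a smooth isometric extension of $A$ with connected fibers.
Every action $\alpha$ containing such an $f$ descends under $h$ to an affine
action on $N$ (Lemma~\ref{l.descend}), which we call the \emph{base action}.

\begin{theoremalph}\label{t.A}
Let $\alpha:\ZZ^k\to\diff^\infty(M)$ contain a bunched partially hyperbolic
diffeomorphism $f$ that is fibered over a nilmanifold. Assume that the base
action has no rank-one factor and that $f$ is accessible. Then $\alpha$ is
$C^\infty$-conjugate to an affine action on a nilmanifold, and the fibers of
$h$ correspond to the orbits of a central torus.
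\end{theoremalph}

When the fibration has the homotopy type of a non-abelian central extension,
accessibility is a conclusion.

\begin{theoremalph}\label{t.B}
Let $M=\Gamma_0\backslash G_0$ be a nilmanifold. Let $C_0\subset[G_0,G_0]$ be a
connected central subgroup of $G_0$ that meets $\Gamma_0$ in a lattice, and let
$P:M\to N=M/C_0$ be the projection. Let $\alpha:\ZZ^k\to\diff^\infty(M)$
contain a bunched partially hyperbolic diffeomorphism $f$, fibered over $N$ by
a map homotopic to $P$. If the base action has no rank-one factor, then $f$ is
accessible and $\alpha$ is $C^\infty$-conjugate to an affine action on $M$.
\end{theoremalph}

\begin{Remark}\rm
\begin{enumerate}
\item In the setting of \cite[Theorem A]{Sa}, the map $f$ is fibered by
\cite[Theorem 1.1]{Sa} and $c=1$. So Theorem~\ref{t.B} contains that result,
and extends it to nilmanifolds of any step and centers of any dimension.
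\item Theorem~\ref{t.A} assumes nothing about the topology of the fibers. In
particular, a bunched accessible system whose fibers are not tori lies in no
$\ZZ^k$-action whose base action is free of rank-one factors.
\item No element of the action other than $f$ is assumed partially hyperbolic,
and the other elements may expand the fibers at any rate.
\item Here is a model with $c=2$ and step $3$. A diagonalizable subgroup
$\ZZ^2\subset{\rm SL}(3,\ZZ)$ of hyperbolic matrices acts on the free $3$-step
nilpotent Lie algebra on three generators. In degree $3$, divide by the
invariant complement of the plane of fixed vectors. The result is an
$8$-dimensional nilmanifold, fibered by $2$-tori over a $6$-dimensional Anosov
action.
\end{enumerate}
\end{Remark}

Let $\cZ^\infty(f)$ be the centralizer of $f$ in $\diff^\infty(M)$, and let
$\cZ^\infty_c(f)$ be the subgroup that maps every fiber to itself.

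\begin{corollaryalph}\label{c.C}
Let $f$ be an accessible bunched partially hyperbolic diffeomorphism, fibered
over an Anosov automorphism of $\TT^d$ with irreducible characteristic
polynomial. Then
\begin{itemize}
\item either $f$ and $\cZ_c^\infty(f)$ generate a finite index subgroup of
$\cZ^\infty(f)$;
\item or $f$ is $C^\infty$-conjugate to an affine map of a nilmanifold.
\end{itemize}
\end{corollaryalph}

As in \cite{Sa}, which follows Spatzier and Vinhage \cite{SV}, we let the
stable and unstable subgroups of the base act on $M$ by holonomy, and we show
that they generate a Lie group. The usual order is to build a topological
conjugacy first and to prove smoothness afterwards. We reverse it. An entropy
count shows that every invariant lift of Haar measure is invariant under the
holonomies. We deduce that every continuous invariant section of an equivariant
vector bundle is smooth along holonomy orbits. This allows us to take Lie
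brackets of the holonomy flows, although their generators are only known to be
continuous, and the brackets span a finite dimensional nilpotent Lie algebra.

The use of Weyl chamber walls goes back to Katok and Spatzier \cite{KS}. The
entropy count is a quantitative relative of the invariance principle
\cite{Le,AV}. The smoothness argument combines the construction of
non-stationary normal forms \cite{GK,KaS} with the finite dimensional function
spaces from Margulis' proof of superrigidity \cite{Ma}.

Our proof needs both the fibration and the bunching inequality.

\begin{Question}
Does Theorem~\ref{t.A} hold for $c\ge2$ without bunching?
\end{Question}

\section{Preliminaries}

This section sets up the holonomy actions and the suspension, and records two
auxiliary lemmas. From Section~\ref{s.fibered} on, $f$ is bunched and fibered
by $h:M\to N=\Gamma\backslash H$ over $A$.

\subsection{Lyapunov subgroups}

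Let $\rho$ be an affine $\ZZ^k$-action on $N$ such that $A=\rho(t_0)$ is
Anosov. We write $L_t$ both for the linear part of $\rho(t)$ and for its
derivative on the Lie algebra $\fh$ of $H$, and we put $L=L_{t_0}$. There is a
decomposition $\fh=\bigoplus\fh_\lambda$ indexed by the \emph{Lyapunov
functionals} $\lambda:\RR^k\to\RR$, where the eigenvalues of $L_t$ on
$\fh_\lambda$ have modulus $e^{\lambda(t)}$. No $\lambda$ vanishes at $t_0$.
For a Lyapunov functional $\chi$, put
$$\fv^\chi=\bigoplus_{r>0}\fh_{r\chi},\qquad V^\chi=\exp\fv^\chi .$$
The $V^\chi$ with $\chi(t_0)<0$ generate the stable subgroup $V^s$, and the
others generate the unstable subgroup $V^u$. The stable and unstable leaves of
$A$ are the orbits $pV^s$ and $pV^u$.

\begin{Lemma}\label{l.U}
Assume that $\rho$ has no rank-one factor. For each $\chi$, the group $U$
generated by the $V^{\chi'}$ with $\chi'\notin\RR\chi$ acts ergodically on $N$.
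\end{Lemma}

\begin{proof}
The closure of the image of $U$ in the torus $\Gamma\backslash H/[H,H]$ is a
subtorus invariant under the linear parts. Suppose it is proper. Then the
quotient has a rationally irreducible quotient all of whose Lyapunov
functionals are proportional to $\chi$. There the linear parts are units of a
number field whose logarithmic images lie on a line. By Dirichlet's theorem
they form a virtually cyclic group, which gives a rank-one factor. So the image
of $U$ is dense, and some one-parameter subgroup of $U$ is ergodic on the
torus. By Green's theorem \cite{AGH}, it is ergodic on $N$.
\end{proof}

\subsection{Holonomies of a fibered system}\label{s.fibered}

The fibers are compact and $h$ is locally trivial. Hence two nearby points of
one fiber lie in a common small center disc, and each fiber is covered by a
bounded number of such discs. It follows that the intrinsic and ambient
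distances on fibers are uniformly comparable, and that each fiber is covered by
$O(r^{-c})$ balls of radius $r\le1$.

\begin{Lemma}\label{l.holonomy}
\begin{enumerate}
\item The map $h$ is H\"older continuous, and sends each leaf $W^*(x)$
homeomorphically onto $h(x)V^*$, for $*=s,u$. Denote by $xv$ the point of
$W^*(x)$ above $h(x)v$. This defines continuous right actions of $V^s$ and
$V^u$ on $M$.
\item The eigenvalues of $L$ have modulus at most $e^{-a_s}$ or at least
$e^{a_u}$.
\item For $v$ in a compact subset of $V^s$ or $V^u$, the map $x\mapsto xv$ is
Lipschitz on each fiber, with a uniform constant.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) If $d(x,y)$ is exponentially small in $n$, at a suitable rate, then the
$f$-orbits of $x$ and $y$ stay close at all times $|i|\le n$. So do the
$A$-orbits of $h(x)$ and $h(y)$, and hence $d(h(x),h(y))$ is exponentially
small. Thus $h$ is H\"older.

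The map $h$ sends local strong leaves into local leaves of $A$. It is injective
on them, because they are transverse to the center discs. So
$\dim E^*\le\dim V^*$, and equality holds because $\dim M=\dim N+c$. By
invariance of domain and compactness, the image of a local leaf contains a ball
of uniform size in the leaf of $A$, and the local inverses are jointly
continuous. Iterating by $f^{\pm1}$ gives the global statement.

(2) Let $u\ne0$ lie in the Lie algebra of $V^u$. Dividing $L^nu$ into pieces of
norm at most one, we see that the distance in $W^u$ from $f^n(x)$ to
$f^n(x\exp u)$ is $O(1+|L^nu|)$. This distance grows at least like $e^{a_un}$.
The stable case is symmetric.

(3) A partially hyperbolic diffeomorphism with a uniformly compact center
foliation is dynamically coherent \cite{BB}. Moreover $f$ is center bunched:
for large $n$ and all $x$,
$$\|Df^n|_{E^s(x)}\|\cdot\|Df^n|_{E^c(x)}\|\cdot\|(Df^n|_{E^c(x)})^{-1}\|<1,$$
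and likewise for $f^{-1}$ and $E^u$. Indeed, the last two factors cancel when
$c=1$, and $b_s+b_u<\min(a_s,a_u)$ when $c\ge2$. For a dynamically coherent,
center bunched $C^2$ diffeomorphism, the strong holonomies between center
leaves are uniformly $C^1$ \cite[Theorem B]{PSW}. The maps $x\mapsto xv$ are
such holonomies.
\end{proof}

\subsection{The centralizer descends to the base}

Commuting diffeomorphisms preserve the invariant foliations of $f$ and are
linearized by the same semi-conjugacy. This principle is used in \cite{DWX},
and in \cite[Section 2]{GSXZ} for derived-from-Anosov maps. We need the
following form of it.

\begin{Lemma}\label{l.descend}
For each $g\in\cZ^\infty(f)$ there is an affine map $B$ of $N$ with
$h\circ g=B\circ h$. If $L_B$ is its linear part, then $g(xv)=g(x)L_B(v)$ for
$v\in V^s\cup V^u$.
\end{Lemma}

\begin{proof}
The three bundles and the strong leaves are characterized by growth rates, so
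$g$ preserves them. We check that $h$ is constant on every short $C^1$ curve
$\gamma$ tangent to $E^c$. Let $q$ be a smooth submersion, defined near
$h(\gamma)$, whose level sets are the local stable leaves of $A$. Cut $\gamma$
into $O(e^{b_un})$ arcs that stay small during $n$ iterates. By
Lemma~\ref{l.holonomy}(2), $q\circ h$ varies by $O(e^{-an})$ on each arc, for
any $a<a_u$. Letting $n\to\infty$, we find that $h(\gamma)$ lies in a local
stable leaf. By symmetry it lies in a local unstable leaf, so it is a point.

Hence $g$ permutes the fibers, and induces a homeomorphism $B$ of $N$ commuting
with $A$. Such a homeomorphism is affine, by the theorem of Adler--Palais and
Walters \cite{AP,Wal}. The last formula follows from the definition of $xv$.
\end{proof}

\subsection{The suspension}\label{s.suspension}

Let $\alpha$ be an action with $\alpha(t_0)=f$, and let $\rho$ be its base
action. Let $o_t\in\Aut(H)$ be the elliptic part of $L_t$ in the real Jordan
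decomposition. The closure $O$ of $\{o_t\}$ is a compact abelian Lie group. The
automorphism $L_to_t^{-1}$ has positive eigenvalues, and its logarithm is a
derivation that depends additively on $t$. Extending linearly, we obtain a
homomorphism
$$\sigma:\AAA=\RR^k\times O\to\Aut(H),\qquad \sigma(t,o_t)=L_t\quad(t\in\ZZ^k).$$
For $t\in\RR^k\subset\AAA$, the only eigenvalue of $\sigma(t)$ on $\fh_\lambda$
is $e^{\lambda(t)}$.

We write $\AAA$ additively, and embed $\ZZ^k$ in it as a cocompact lattice by
$\iota(t)=(t,o_t)$. Let $\wh M$ be the quotient of $\AAA\times M$ by
$(\ba+\iota(t),x)\sim(\ba,\alpha(t)x)$. It is a closed manifold. The groups
$\RR^k$ and $V^\chi$ act on it by
$$t[\ba,x]=[t+\ba,x],\qquad [\ba,x]v=[\ba,\,x\,\sigma(\ba)^{-1}(v)],$$
and these actions satisfy
\begin{equation}\label{e.normalize}
t(xv)=(tx)\,\sigma(t)(v),\qquad x\in\wh M .
\end{equation}
The same construction gives $\wh N$, on which all of $H$ acts, and an
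equivariant map $\wh h:\wh M\to\wh N$. We denote by $F_p$ its fiber over $p$. An
$\alpha$-invariant probability $\mu$ on $M$, together with Haar measure on
$\AAA/\ZZ^k$, induces an $\RR^k$-invariant probability $\wh\mu$ on $\wh M$.

\begin{Lemma}\label{l.base-wall}
Assume that $\rho$ has no rank-one factor and that $h_*\mu$ is Haar measure.
Let $T=\ker\chi\subset\RR^k$. Then $\wh h_*\nu$ is $H$-invariant for almost
every $T$-ergodic component $\nu$ of $\wh\mu$.
\end{Lemma}

\begin{proof}
If $\chi'\notin\RR\chi$, then some $t\in T$ contracts $V^{\chi'}$. By Mautner's
argument, every $T$-invariant $L^2$ function on $\wh N$ is
$V^{\chi'}$-invariant. By Lemma~\ref{l.U} it is $H$-invariant. So the
$T$-ergodic components of the $H$-invariant measure $\wh h_*\wh\mu$ are
$H$-invariant. The measures $\wh h_*\nu$ are these components, by uniqueness of
the ergodic decomposition.
\end{proof}

\subsection{Words in nilpotent groups}

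A \emph{letter} is an element of some $\fv^\chi$, and a \emph{word} is a finite
sequence $\bw=(u_1,\dots,u_m)$ of letters. Words act on $M$ by
$$x\bw=x\exp(u_1)\cdots\exp(u_m).$$
Let $G$ be a simply connected nilpotent Lie group, with a linear map from $\fh$
to its Lie algebra whose image generates. We write $[\bw]_G$ for the product of
the $\exp u_i$ in $G$.

One example is the free nilpotent group $G_R$ of step $R$ on the vector space
$\fh$. It carries dilations $\Delta_\delta$, which multiply all letters by
$\delta$.

\begin{Lemma}\label{l.words}
\begin{enumerate}
\item There are letters $u_1,\dots,u_m$ and smooth functions $s_i:G\to\RR$ such
that the word $\omega(g)=(s_1(g)u_1,\dots,s_m(g)u_m)$ has product $g$, and
$\omega(e)$ acts trivially on $M$.
\item If $G$ has step $\ell$, then every element at distance at most
$\delta\le1$ from $e$ is the product of a word of fixed length with letters of
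size $O(\delta^{1/\ell})$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For each quotient of the lower central series, choose a basis consisting of
brackets $Z_i=[v_1,[v_2,\dots]]$ of letters. Let $\bc_i(s)$ be the
corresponding iterated group commutator of $sv_1,v_2,\dots$, regarded as a
word. Its product is $\exp(sZ_i)$ modulo the next term of the series, and
$\bc_i(0)$ cancels. The map $(s_i)\mapsto\prod[\bc_i(s_i)]_G$ is triangular,
hence a diffeomorphism onto $G$. This proves (1).

For (2), lift the element to $\exp Z\in G_\ell$ with $|Z|=O(\delta)$. This is
the image of a bounded element under $\Delta_{\delta^{1/\ell}}$. Apply (1) in
$G_\ell$.
\end{proof}

\subsection{Regularity}

The next lemma turns smoothness almost everywhere into uniform smoothness. Its
proof, an interpolation argument in the spirit of \cite{Yo}, is in
Appendix~\ref{s.appendix}.

\begin{Lemma}\label{l.bootstrap}
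Let $f$ be a homeomorphism of a compact metric space $X$ that preserves a fully
supported probability $\mu$. Let $L$ be a linear map of a finite dimensional
normed space $\fv$ with $\|L\|<1$, and let $\Theta:\RR^D\to\RR^D$ be smooth and
compactly supported. Let $(x,u)\mapsto\Upsilon_x(u)\in\RR^D$ be continuous on
$X\times\fv$, with
$$\Upsilon_x=\Theta\circ\Upsilon_{f(x)}\circ L .$$
If $\Upsilon_x$ is $C^\infty$ near $0$ for almost every $x$, then every
$\Upsilon_x$ is $C^\infty$, and all its derivatives are continuous in $(x,u)$.
\end{Lemma}

\section{Rigidity of fibered higher rank actions:\\
Proof of Theorems~\ref{t.A} and~\ref{t.B}}

\begin{Notation}\rm
In this section $f=\alpha(t_0)$ is bunched and fibered, and the base action
$\rho$ has no rank-one factor. Since $\ZZ^k$ is amenable and Haar measure on
$N$ is ergodic, there is an ergodic $\alpha$-invariant probability $\mu$ that
projects to Haar measure. We fix one, and put $X=\supp\mu$.
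\end{Notation}

Both theorems will follow from the next statement, which does not assume
accessibility.

\begin{Theorem}\label{t.structure}
The set $X$ is invariant under $V^s$ and $V^u$. There are a simply connected
nilpotent Lie group $G$, whose Lie algebra $\fg$ is generated by a linear copy
of $\fh$, and a continuous $\mu$-preserving right action of $G$ on $X$, with
the following properties.
\begin{enumerate}
\item Every word satisfies $x\bw=x[\bw]_G$. In particular, the $G$-orbits are
accessibility classes.
\item The identity map of $\fh$ extends to a homomorphism $\pi:G\to H$ with
connected central kernel $K$, and $h(xg)=h(x)\pi(g)$.
\item Each $L_t$ extends to an automorphism $\tilde L_t$ of $G$, and
$\alpha(t)(xg)=\alpha(t)(x)\tilde L_t(g)$.
\item The maps $g\mapsto xg$ from $G$ to $M$ are $C^\infty$, and no non-trivial
one-parameter subgroup acts trivially on $X$.
\end{enumerate}
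\end{Theorem}

We prove it in Sections~\ref{s.invariance}--\ref{s.integration}.

\subsection{The lifts of Haar measure: holonomy invariance}\label{s.invariance}

Fix $\chi$, and put $V=V^\chi$ and $T=\ker\chi$. The operators $\sigma(t)$,
$t\in\RR^k$, commute and have real eigenvalues. Refining the lower central
series of $V$, we get connected normal subgroups
$$\{e\}=V_0\subset V_1\subset\dots\subset V_{\dim V}=V,\qquad\dim V_j=j,$$
each invariant under $\sigma(\RR^k)$. Let $\fv_j$ be their Lie algebras. When
$j$ is fixed, we choose $w\in\fv_{j+1}\setminus\fv_j$ and put $w_s=\exp(sw)$.
There is a Lyapunov functional $\lambda$, a positive multiple of $\chi$, such
that
\begin{equation}\label{e.scale}
\sigma(t)w\in e^{\lambda(t)}w+\fv_j,\qquad
\sigma(t)(w_s)\in w_{e^{\lambda(t)}s}V_j .
\end{equation}

\begin{Proposition}\label{p.invariance}
Almost every $T$-ergodic component $\nu$ of $\wh\mu$ is $V$-invariant.
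\end{Proposition}

\begin{proof}
Assume by induction that almost every $\nu$ is $V_j$-invariant. Write $\nu v$
for the image of $\nu$ under $v$. The set $\{s:\nu w_s=\nu\}$ is a closed
subgroup of $\RR$. By \eqref{e.scale}, it is multiplied by $e^{\lambda(t)}$
when $\nu$ is replaced by $t_*\nu$. By Poincar\'e recurrence it is almost
surely $\RR$ or $\{0\}$.

Suppose that it is $\{0\}$ for a set of components of positive measure. This
set is $\RR^k$-invariant, and we condition on it. Choose the following at
random:
\begin{itemize}
\item a pair $\zeta=(\nu,p)$, where $\nu$ is such a component and $p\in\wh N$
has law $\wh h_*\nu$;
\item a number $s$, uniform in $[0,1)$ and independent of $\zeta$;
\item a point $y$ with law $\nu_{pw_s}$, where $\nu_q$ denotes the conditional
measure of $\nu$ on $F_q$.
\end{itemize}
By Lemma~\ref{l.base-wall}, the law of $\zeta$ is invariant under
$(\nu,p)\mapsto(\nu,pg)$ for $g\in H$, so $y$ is well defined. The law of
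$\zeta$ is also $\RR^k$-invariant. Put $z=yw_{-s}\in F_p$.

We shall show that $z$ carries more information about $s$ than a
$c$-dimensional fiber can hold.

\begin{Claim}\label{c.decode}
Almost surely, $s$ is a Borel function of $(\zeta,z)$.
\end{Claim}

\begin{proof}[Proof of the claim]
Given $(\nu,s)$, the point $z$ has law $\nu w_{-s}$. The measure $\nu$ is
ergodic for the action of $T\ltimes V_j$. By \eqref{e.normalize} and
\eqref{e.scale}, $w_s$ normalizes this action, so $\nu w_{-s}$ is ergodic too.

By Varadarajan's theorem \cite{Va}, there is a Borel map $\mathsf e$ from
$\wh M$ to the space of measures such that $\mathsf e(x)=\eta$ for
$\eta$-almost every $x$, for \emph{every} ergodic measure $\eta$. So
$\mathsf e(z)=\nu w_{-s}$ almost surely. The Borel map
$(\nu,s)\mapsto(\nu,\nu w_{-s})$ is injective, and thus has a Borel inverse.
\end{proof}

Let $\tau=\log2/\lambda(t_0)$, and let $g_i$ be the action of
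$i\tau t_0\in\RR^k$. Write $s=s_i+2^{-i}s'$ with $s_i\in2^{-i}\ZZ$ and
$s'\in[0,1)$, and put
$$\zeta'=(\nu',p')=\big((g_i)_*\nu,\ g_i(pw_{s_i})\big),\qquad
z'=g_i(zw_{s_i}).$$

\begin{Claim}\label{c.selfsimilar}
For each $i\ge0$, the triples $(\zeta',s',z')$ and $(\zeta,s,z)$ have the same
law.
\end{Claim}

\begin{proof}[Proof of the claim]
Given $s_i$, the pair $(\zeta',s')$ has the law of $(\zeta,s)$. By
\eqref{e.scale},
$$\sigma(i\tau t_0)(w_{2^{-i}s'})=w_{s'}v,$$
where $v\in V_j$ depends only on $i$ and $s'$. So $g_i(y)$ has conditional law
$\nu'_{p'w_{s'}v}$. Since $\nu'$ is $V_j$-invariant, $g_i(y)v^{-1}$ has
conditional law $\nu'_{p'w_{s'}}$. Finally $z'=g_i(y)v^{-1}w_{-s'}$.
\end{proof}

Let $d_1,d_2,\dots$ be the binary digits of $s$, and fix $0<\delta<1/2$. Embed
$\wh M$ in a Euclidean space. By Claim~\ref{c.decode} and Lusin's theorem,
there is a compact set $\cC$ of triples, of probability greater than
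$1-\delta$, on which $d_1$ is a continuous function of $(\zeta,z)$. So there is
$\e>0$ such that two triples in $\cC$ with the same $\zeta$ and different first
digits have their points $z$ at distance greater than $\e$.

Put $b=b_u$ if $\tau>0$ and $b=b_s$ if $\tau<0$. Up to uniformly bounded
factors, $g_i$ acts on fibers like $f^{\lfloor i\tau\rfloor}$. By
Lemma~\ref{l.holonomy}(3), the map $z\mapsto z'$ is therefore Lipschitz on
$F_p$, with constant $C_1e^{b|\tau|i}$. Given $n$, partition the Euclidean
space into congruent cubes of diameter $\e C_1^{-1}e^{-b|\tau|n}$, and let
$\cQ$ be the cube containing $z$. Writing $\mathsf H$ for Shannon entropy, and
counting the cubes that meet $F_p$, we get
$$\mathsf H(\cQ\mid\zeta)\le cb|\tau|n+O(1).$$

Let $i<n$. The data $(d_1,\dots,d_i,\zeta,\cQ)$ determine $\zeta'$, and locate
$z'$ in a set of diameter at most $\e$. Hence they determine the first digit of
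$s'$, which is $d_{i+1}$, whenever $(\zeta',s',z')\in\cC$. By
Claim~\ref{c.selfsimilar} and Fano's inequality,
$$\mathsf H(d_{i+1}\mid d_1,\dots,d_i,\zeta,\cQ)\le
\mathsf H(\delta):=-\delta\log\delta-(1-\delta)\log(1-\delta).$$
Adding these bounds,
$$n\log2=\mathsf H(d_1,\dots,d_n\mid\zeta)\le
cb|\tau|n+n\mathsf H(\delta)+O(1).$$
Letting $n\to\infty$ and then $\delta\to0$, we obtain $|\lambda(t_0)|\le cb$.
But Lemma~\ref{l.holonomy}(2) and bunching give $|\lambda(t_0)|>cb$. This
contradiction shows that almost every $\nu$ is $V_{j+1}$-invariant.
\end{proof}

\begin{Corollary}\label{co.invariance}
The measure $\mu$ and the set $X$ are invariant under every $V^\chi$. Every
$\ker\chi$-invariant measurable subset of $\wh M$ is $V^\chi$-invariant modulo
$\wh\mu$.
\end{Corollary}

\begin{proof}
By the proposition $\wh\mu$ is $V^\chi$-invariant, and hence so is $\mu$. A
$\ker\chi$-invariant set has measure $0$ or $1$ for almost every component
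$\nu$, and $\nu$ is $V^\chi$-invariant.
\end{proof}

\subsection{Invariant sections: smoothness along the holonomies}

An \emph{equivariant bundle} is a smooth vector bundle $E\to M$ of finite rank,
together with a lift of $\alpha$ to an action by smooth bundle automorphisms.

\begin{Proposition}\label{p.smooth}
Let $S:X\to E$ be a continuous invariant section of an equivariant bundle. For
each $\chi$ and each $x\in X$, the map $u\mapsto S(x\exp u)$ from $\fv^\chi$ to
the total space of $E$ is $C^\infty$. All its derivatives are continuous in
$(x,u)$.
\end{Proposition}

For the constant section of the trivial line bundle, this says that the
$V^\chi$-orbits are smoothly parametrized.

\begin{proof}
We keep the notation of Section~\ref{s.invariance}. We assume $\chi(t_0)<0$;
otherwise we replace $f$ by $f^{-1}$. Let $\hat f$ be the lift of $f$ to $E$.
It acts on sections of $E^*$ by pull-back $f^*$ and push-forward
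$f_*=(f^*)^{-1}$.

Put $a=a_s/2$. On bounded pieces of stable leaves, the derivatives of $f^n$ of
any fixed order $m\ge1$ are $O(e^{-an})$. There is $\kappa_1\ge0$, independent
of $m$, such that the $C^m$ norms of the cocycle $\hat f^n$ on these pieces are
$O(e^{\kappa_1n})$. Choose $\kappa>0$ such that $f_*$ has norm less than
$e^\kappa$ on $1$-jets of sections of $E^*$. Then choose $r\ge1$ with
$$(r+1)a>\kappa+\kappa_1 .$$

For $x\in X$, let $\cF_x$ be the space of all $\psi\in C(V)$ that are locally
uniform limits
$$\psi(v)=\lim_{n\to\infty}\langle\varphi_n,S\rangle\big(f^n(xv)\big),$$
where the $\varphi_n$ are smooth sections of $E^*$ with
$\|\varphi_n\|_{C^{r+1}}=O(e^{\kappa n})$. Since $\alpha$ commutes with $f$ and
preserves $S$, we have $\cF_{\alpha(t)x}=\cF_x\circ L_t^{-1}$. So the formula
$\cF_{[\ba,x]}=\cF_x\circ\sigma(\ba)^{-1}$ defines these spaces on
$\supp\wh\mu$, and there
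\begin{equation}\label{e.F}
\cF_{tx}=\cF_x\circ\sigma(t)^{-1}\quad(t\in\RR^k),\qquad
\cF_{xv}=\{\psi(v\,\cdot):\psi\in\cF_x\}\quad(v\in V).
\end{equation}

\begin{Claim}
The dimension of $\cF_x$ is bounded independently of $x$.
\end{Claim}

\begin{proof}[Proof of the claim]
In a chart, replace $\varphi_n$ by its Taylor polynomial of degree $r$ at
$f^n(x)$. For $v$ in a compact set the error is
$O(e^{\kappa n}e^{-(r+1)an})$, which tends to $0$. So every element of $\cF_x$
is a pointwise limit of functions taken from a fixed sequence of vector spaces
of dimension at most some $D$. Hence $\det(\psi_i(v_l))=0$ for any
$\psi_0,\dots,\psi_D\in\cF_x$ and $v_0,\dots,v_D\in V$. Thus $\dim\cF_x\le D$.
\end{proof}

\begin{Claim}\label{c.poly}
For almost every $x$, the space $\cF_x$ consists of polynomials on $V$.
\end{Claim}

\begin{proof}[Proof of the claim]
We work on $\wh M$, and show by induction that the restrictions to $V_j$ are
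almost surely polynomials of bounded degree. This is trivial for $j=0$. Assume
it for $j$. By \eqref{e.F}, the $V$-invariance of $\wh\mu$, Fubini's theorem
and continuity, the following holds for almost every $x$: each $\psi\in\cF_x$
can be written as
$$\psi(w_sv)=\sum_i\psi_i(s)\,P_i(v),\qquad s\in\RR,\ v\in V_j .$$
Here the $P_i$ form a fixed finite basis of polynomials, and the $\psi_i$ are
continuous.

Consider the family of curves $\gamma(s)=\exp(sw')v$, with $w'\in w+\fv_j$ and
$v\in V_j$. Let $\cG_x\subset C(\RR)$ be the closed span of all
$\psi\circ\gamma$ with $\psi\in\cF_x$. The curve $w_{-s}\gamma(s)$ lies in
$V_j$ and is polynomial of bounded degree. So $\cG_x$ lies in the span of
boundedly many functions $s^m\psi_i(s)$, and almost surely has bounded
dimension.

The family of curves is permuted by
$\gamma\mapsto\sigma(t)^{-1}\gamma(e^{\lambda(t)}\,\cdot)$, by \eqref{e.scale}.
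It is also permuted by $\gamma\mapsto w_{s_0}\gamma(\cdot-s_0)$, because $V_j$
is normal. Therefore \eqref{e.F} gives
\begin{equation}\label{e.G}
\cG_{tx}=\{\phi(e^{-\lambda(t)}\,\cdot):\phi\in\cG_x\},\qquad
\cG_{xw_{s_0}}=\{\phi(\cdot+s_0):\phi\in\cG_x\}.
\end{equation}

The set $\{(x,\psi):\psi\in\cF_x\}$ is the projection of a Borel set, hence
analytic. So for each open set $\mathcal O\subset C(\RR)$, the set
$\{x:\cG_x\cap\mathcal O\ne\emptyset\}$ is analytic, hence measurable. It is
$T$-invariant by \eqref{e.G}, and so $V$-invariant modulo $\wh\mu$ by
Corollary~\ref{co.invariance}. Countably many such sets determine $\cG_x$. Thus
$\cG_{xw_{s_0}}=\cG_x$ for almost every $x$ and all rational $s_0$.

By \eqref{e.G}, $\cG_x$ is then invariant under all translations. These form a
continuous one-parameter group of linear maps of a finite dimensional space.
When $x$ is replaced by $tx$, the spectral radius of its generator is
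multiplied by $e^{-\lambda(t)}$. By Poincar\'e recurrence, the spectral radius
vanishes almost everywhere. So $\cG_x$ consists of polynomials of bounded
degree. Now $w_sv$ is one of our curves for each $v$, so every $\psi_i$ is such
a polynomial. This completes the induction.
\end{proof}

\begin{Claim}\label{c.enough}
For $\mu$-almost every $x$ and every $1$-jet $\xi$ of a section of $E^*$ at
$x$, there is a $C^\infty$ section $\Psi$ of $E^*$ over $W^s(x)$ such that
\begin{itemize}
\item the $1$-jet of $\Psi$ at $x$ is the restriction of $\xi$;
\item the function $v\mapsto\langle\Psi,S\rangle(xv)$ belongs to $\cF_x$.
\end{itemize}
\end{Claim}

\begin{proof}[Proof of the claim]
Apply Oseledets' theorem to the cocycle $f_*$ on $r$-jets. By the choice of
$\kappa$, the Oseledets spaces with exponent at least $\kappa$ project to zero
in the space of $1$-jets. So $\xi$ extends to an $r$-jet $\tilde\xi$ with
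$\|f^n_*\tilde\xi\|=O(e^{\kappa n})$. Choose sections $\varphi_n$ whose $r$-jet
at $f^n(x)$ is $f_*^n\tilde\xi$, and whose $C^m$ norms are $O(e^{\kappa n})$ for
every $m$.

The section $f^*\varphi_{n+1}-\varphi_n$ has zero $r$-jet at $f^n(x)$. By the
chain rule, its composition with $f^n$ has $C^m$ norm
$O(e^{\kappa n}e^{-(r+1)an})$ on bounded pieces of $W^s(x)$, for every $m$.
Including the factor $\hat f^n$, we get
$$\big\|(f^{n+1})^*\varphi_{n+1}-(f^n)^*\varphi_n\big\|_{C^m}
=O\big(e^{(\kappa+\kappa_1-(r+1)a)n}\big)$$
on these pieces. So $(f^n)^*\varphi_n$ converges in $C^\infty$ to a section
$\Psi$. Each term has $1$-jet $\xi$ at $x$, and invariance of $S$ gives the
second property.
\end{proof}

Apply Claims~\ref{c.poly} and~\ref{c.enough} first to the constant section of
the trivial line bundle. For almost every $x$, we get smooth local coordinates
on $W^s(x)$ at $x$ in which $v\mapsto xv$ is polynomial. Apply them next to
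$S$. We get a smooth local frame of $E^*$ along $W^s(x)$ in which the
components of $v\mapsto S(xv)$ are polynomial. Hence
$\Upsilon_x(u)=S(x\exp u)$ is $C^\infty$ near $0$ for almost every $x$.

Finally, embed $E$ in some $\RR^D$, and extend $\hat f^{-1}$ from a
neighborhood of $S(X)$ to a compactly supported smooth map $\Theta$. Choose a
norm on $\fv^\chi$ with $\|L\|<1$. Invariance of $S$ gives
$\Upsilon_x=\Theta\circ\Upsilon_{f(x)}\circ L$, and Lemma~\ref{l.bootstrap}
ends the proof.
\end{proof}

\subsection{The brackets of the holonomies: a nilpotent Lie algebra}

Let $\cS\subset C(X)$ be the set of all functions $\langle\varphi,S\rangle$,
where $S$ is a continuous invariant section over $X$ of an equivariant bundle
$E$, and $\varphi$ is a smooth section of $E^*$. Direct sums and tensor
products show that $\cS$ is an algebra. It contains the restrictions of smooth
functions on $M$. For a letter $u$ and $\psi\in\cS$, put
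$$\partial_u\psi(x)=\frac{d}{ds}\Big|_{s=0}\psi(x\exp su).$$
By Proposition~\ref{p.smooth}, $\partial_u\langle\varphi,S\rangle(x)$ exists
and is continuous in $x$. It is linear in $u\in\fv^\chi$ and in the $1$-jet of
$\varphi$ at $x$. So it equals $\langle u\otimes j^1\varphi,S'\rangle(x)$ for a
continuous section $S'$ of $(\fv^\chi\otimes J^1E^*)^*$. This section is
invariant, by Lemma~\ref{l.descend}. Hence $\partial_u$ is a derivation from
$\cS$ to itself.

Applying Taylor's formula to one letter at a time, we obtain the following. If
$\psi\in\cS$, and $\bw=(u_1,\dots,u_m)$ has bounded length and letters of size
$O(\delta)$, then
\begin{equation}\label{e.taylor}
\psi(x\bw)=\big[e^{\partial_{u_1}}\cdots e^{\partial_{u_m}}\big]_{\le R}\,
\psi(x)+O(\delta^{R+1})
\end{equation}
uniformly in $x\in X$. Here $[\,\cdot\,]_{\le R}$ keeps the terms of degree at
most $R$ in the letters.

Let $\ff$ be the free Lie algebra on the vector space $\fh$. The map
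$u\mapsto\partial_u$ extends to a Lie homomorphism $Z\mapsto\partial_Z$ from
$\ff$ to the derivations of $\cS$. The identity of $\fh$ extends to a Lie
homomorphism $\pi:\ff\to\fh$. On smooth functions, $\partial_Z$ is given by a
continuous vector field $\bar Z:X\to TM$.

Let $\cS_0$ be the span of all $\partial_{u_1}\cdots\partial_{u_q}\varphi$,
with $q\ge0$ and $\varphi\in C^\infty(M)$. Each $\psi\in\cS_0$ is uniformly
H\"older on the sets $X\cap h^{-1}(p)$. Indeed, if $\psi$ has this property,
then so does $\psi(\cdot\exp su)$ for $|s|\le1$, by Lemma~\ref{l.holonomy}(3).
The property passes to $\partial_u\psi$, with half the exponent, because
$$\partial_u\psi=s^{-1}\big(\psi(\cdot\exp su)-\psi\big)+O(s).$$

\begin{Lemma}\label{l.brackets}
Let $Z\in\ff$.
\begin{enumerate}
\item If $\pi(Z)=0$, then $\bar Z$ is tangent to $E^c$.
\item If $\bar Z=0$, then $\pi(Z)=0$ and $\partial_Z$ vanishes on $\cS_0$.
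\end{enumerate}
\end{Lemma}

\begin{proof}
Write $Z=Z_1+\dots+Z_\ell$ by degree, and let $R$ exceed both $\ell$ and the
step of $H$. In $G_R$ we have
$$\exp(\delta^\ell Z)=\Delta_\delta\exp\Big(\sum_i\delta^{\ell-i}Z_i\Big).$$
By Lemma~\ref{l.words}(1), for $0<\delta\le1$ this is the product of a word
$\bc_\delta$ of fixed length with letters of size $O(\delta)$. Then
$[\bc_\delta]_H=\exp(\delta^\ell\pi(Z))$, and \eqref{e.taylor} gives
\begin{equation}\label{e.commutator}
\psi(x\bc_\delta)=\sum_{i=0}^R\frac{\delta^{i\ell}}{i!}\,\partial_Z^i\psi(x)
+O(\delta^{R+1}),\qquad\psi\in\cS .
\end{equation}
If $\pi(Z)=0$, then $x\bc_\delta$ lies in the fiber of $x$. By
\eqref{e.commutator}, in a chart
$\bar Z(x)=\lim_{\delta\to0}\delta^{-\ell}(x\bc_\delta-x)$. This proves (1).

If $\bar Z=0$, then \eqref{e.commutator} applied to smooth functions gives
$d(x\bc_\delta,x)=O(\delta^{R+1})$. Since $h$ is H\"older and $R$ is arbitrary,
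this forces $\pi(Z)=0$. So $x\bc_\delta$ and $x$ lie in one fiber. If
$\psi\in\cS_0$ is $\theta$-H\"older on fibers, then \eqref{e.commutator} gives
$$\delta^\ell\,\partial_Z\psi(x)=O(\delta^{\ell+1})+O(\delta^{\theta(R+1)}).$$
Taking $R$ large, we get $\partial_Z\psi=0$.
\end{proof}

Let $\fg$ be the Lie algebra of the operators $\partial_Z|_{\cS_0}$. By
Lemma~\ref{l.brackets}, an element $Z\in\fg$ is determined by its vector field
$\bar Z$, and $\pi$ descends to $\fg$. In particular $\fh$ embeds linearly in
$\fg$. Let $\fk$ be the kernel of $\pi:\fg\to\fh$. Each $L_t$ induces an
automorphism $\tilde L_t$ of $\fg$, and
\begin{equation}\label{e.fields}
D\alpha(t)\,\bar Z(x)=\overline{\tilde L_tZ}\,\big(\alpha(t)x\big).
\end{equation}

\begin{Proposition}\label{p.nilpotent}
The ideal $\fk$ is central, and $\fg$ is finite dimensional and nilpotent.
\end{Proposition}

\begin{proof}
Put $\tilde L=\tilde L_{t_0}$. The algebra $\fg$ is a sum of finite dimensional
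$\tilde L$-invariant subspaces. So $\fg=\bigoplus_\beta\fg_\beta$, where the
eigenvalues of $\tilde L$ on $\fg_\beta$ have modulus $e^\beta$. We have
$[\fg_\beta,\fg_{\beta'}]\subset\fg_{\beta+\beta'}$ and
$\fk=\bigoplus\fk_\beta$, with $\fk_\beta=\fk\cap\fg_\beta$.

Let $0\ne Z\in\fk_\beta$. Then $\bar Z$ is tangent to $E^c$, and is non-zero on
an open subset of $X$, which has positive measure. Since $Z$ lies in a finite
dimensional invariant subspace, \eqref{e.fields} gives
$$\|Df^{n}\bar Z(x)\|\le e^{\beta n+o(|n|)}\qquad(n\to\pm\infty).$$
By Oseledets' theorem, $\beta$ is a center Lyapunov exponent of $f$ on a set of
positive measure.

The center exponents of $f$ are $\alpha$-invariant functions, and hence
constant almost everywhere. Any two of them differ by less than
$\min(a_s,a_u)$: there is only one if $c=1$, and they lie in $[-b_s,b_u]$ if
$c\ge2$. On the other hand,
$[\fh_\lambda,\fk_\beta]\subset\fk_{\beta+\lambda(t_0)}$, and
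$|\lambda(t_0)|\ge\min(a_s,a_u)$ by Lemma~\ref{l.holonomy}(2). So this bracket
vanishes. As $\fh$ generates $\fg$, the ideal $\fk$ is central.

Now $\fg=\fh\oplus\fk$ as a vector space. Hence $[\fg,\fg]$ is spanned by
brackets of two elements of $\fh$, and $\fg=\fh+[\fg,\fg]$ is finite
dimensional. It is a central extension of a nilpotent algebra, so it is
nilpotent.
\end{proof}

\subsection{Integration: the action of the nilpotent group}\label{s.integration}

Let $G$ be the simply connected group with Lie algebra $\fg$. We do not yet
know that the holonomies are differentiable, so Lie's theorem cannot be used to
integrate $\fg$. Instead we use that \eqref{e.taylor} holds to every order.

\begin{Proposition}\label{p.integration}
For $x\in X$, the point $x\bw$ depends only on $x$ and $[\bw]_G$.
\end{Proposition}

\begin{proof}
We consider families of words that depend on $\delta\in(0,1]$, and have bounded
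length and bounded letters. Estimates are uniform in any further parameters. A
family is \emph{small} if its letters are $O(\delta^\e)$ for some $\e>0$. We
write $\bw\approx\bw'$ if $[\bw]_G=[\bw']_G$ and
$$\sup_{x\in X}d(x\bw,x\bw')=O(\delta^R)\quad\text{for every }R.$$
In this case $x\bw$ and $x\bw'$ lie in one fiber. By Lemma~\ref{l.holonomy}(3),
the relation $\approx$ is therefore preserved by concatenation with any family,
on either side.

\begin{Claim}\label{c.small}
Two small families with the same product in $G$ are equivalent.
\end{Claim}

\begin{proof}[Proof of the claim]
It suffices to treat a small family $\bw=(u_1,\dots,u_m)$ with $[\bw]_G=e$. The
Baker--Campbell--Hausdorff formula gives
$e^{u_1}\cdots e^{u_m}=e^{B(u_1,\dots,u_m)}$, as formal series in the letters
with coefficients in the enveloping algebra of $\fg$. Here $B$ is a
$\fg$-valued polynomial without constant term, and it vanishes at our word. The
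truncation of $e^B$ at degree $R$ differs from $\sum_{i\le R}B^i/i!$ by terms
of degree greater than $R$. The enveloping algebra acts on $\cS_0$, so
\eqref{e.taylor} gives
$$\varphi(x\bw)=\varphi(x)+O(\delta^{\e(R+1)})$$
for every smooth $\varphi$ and every $R$.
\end{proof}

\begin{Claim}\label{c.move}
If $\bs$ is small and $u$ is a bounded letter, then $\bs\,u\approx u\,\bs'$ for
some small $\bs'$.
\end{Claim}

\begin{proof}[Proof of the claim]
Let $n=\lceil1/\delta\rceil$ and $\bs_0=\bs$. For $1\le i\le n$,
Lemma~\ref{l.words}(2) provides a small word $\bs_i$ with product
$\exp(-iu/n)[\bs]_G\exp(iu/n)$. By Claim~\ref{c.small},
$\bs_i\,(u/n)\approx(u/n)\,\bs_{i+1}$. Hence, uniformly in $i$,
$$\Big(\tfrac inu\Big)\,\bs_i\,\Big(\tfrac{n-i}nu\Big)\approx
\Big(\tfrac{i+1}nu\Big)\,\bs_{i+1}\,\Big(\tfrac{n-i-1}nu\Big).$$
Adding the $n$ errors, we get $\bs\,u\approx u\,\bs_n$.
\end{proof}

Let $\bw_\tau=(s_1(\tau)u_1,\dots,s_m(\tau)u_m)$, for $\tau\in[0,1]$, be a
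smooth path of words with constant product in $G$. The word
$\bw_{\tau+\delta}$ acts like $\bw_\tau$ with a letter of size $O(\delta)$
inserted after each letter. By Claim~\ref{c.move}, we can move the inserted
letters to the right, and obtain $\bw_{\tau+\delta}\approx\bw_\tau\bs$. Here
$\bs$ is small and has trivial product. By Claim~\ref{c.small},
$d(x\bw_{\tau+\delta},x\bw_\tau)=O(\delta^2)$ uniformly in $\tau$. So
$x\bw_\tau$ does not depend on $\tau$.

Finally, let $\bw$ be any word, and let $\tau\bw$ be obtained by multiplying
its letters by $\tau$. Take $\omega$ from Lemma~\ref{l.words}(1), and consider
the path
$$\bw_\tau=(\tau\bw)\ \omega\big([\tau\bw]_G\big)^{-1}.$$
Its product is $e$, and $\bw_0$ acts trivially. So $\bw_1$ acts trivially on
$X$, that is, $x\bw=x\,\omega([\bw]_G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.structure}]
By Proposition~\ref{p.integration}, the formula $xg=x\,\omega(g)$ defines a
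continuous action of $G$ on $X$ that satisfies (1). It preserves $\mu$ by
Corollary~\ref{co.invariance}. The identities in (2) and (3) hold for letters,
and hence on $G$. The kernel $K=\exp\fk$ is central by
Proposition~\ref{p.nilpotent}.

For $\psi\in\cS_0$ put $\psi_x(g)=\psi(xg)$. Its derivative along the left
invariant field of a letter $u$ is the continuous function
$(\partial_u\psi)_x$. The letters generate the enveloping algebra of $\fg$. So
all distributional derivatives of $\psi_x$ are continuous, and $\psi_x$ is
$C^\infty$, with $Z\psi_x=(\partial_Z\psi)_x$ for $Z\in\fg$. Thus
$g\mapsto xg$ is $C^\infty$, and its derivative at $e$ is
$Z\mapsto\bar Z(x)$. Since $\bar Z=0$ implies $Z=0$, this proves (4).
\end{proof}

\subsection{The accessible case: smooth conjugacy}

\begin{proof}[Proof of Theorem~\ref{t.A}]
Since $f$ is accessible, $X=M$ and $G$ acts transitively. Let $\Lambda$ be the
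stabilizer of a point $x_0$. The group $\pi(\Lambda)$ fixes $h(x_0)$, so it is
discrete, and the identity component of $\Lambda$ lies in $K$. This component
is central, so it acts trivially on $M$. By Theorem~\ref{t.structure}(4) it is
trivial.

Hence $\Lambda$ is discrete, and $\Phi(\Lambda g)=x_0g$ is a smooth
homeomorphism from $\Lambda\backslash G$ to $M$. In particular $\Lambda$ is a
cocompact lattice. By Theorem~\ref{t.structure}(3), the maps
$\Phi^{-1}\alpha(t)\Phi$ are affine. We have $\dim K=c$, so the $K$-orbits are
open in the fibers of $h$. As the fibers are connected, they are $K$-orbits.

It remains to show that $\Phi$ has no critical point. Let $J\ge0$ be its
Jacobian with respect to Haar measure and a Riemannian volume on $M$. The open
set $\Omega=\{J>0\}$ is non-empty by Sard's theorem. The affine map
$\tilde f=\Phi^{-1}f\Phi$ preserves Haar measure, so
$$J(\tilde f^np)=\Jac f^n(\Phi p)\cdot J(p).$$
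Let $u\in\fv^\chi$ with $\chi(t_0)<0$. Let $p\in\Omega$ be recurrent under
$\tilde f$, and put $p'=p\exp u$. The orbits of $p$ and $p'$ approach each
other exponentially fast. So $\Jac f^n(\Phi p)/\Jac f^n(\Phi p')$ is bounded
below by a constant $c_u>0$, independent of $p$ and $n$. Along times at which
$\tilde f^np\to p$, the ratio $J(\tilde f^np')/J(\tilde f^np)$ tends to $1$.
Therefore
$$J(p\exp u)\ge c_u\,J(p).$$
Recurrent points are dense, so this holds for all $p\in\Omega$. The case
$\chi(t_0)>0$ is symmetric. Thus $\Omega$ is $G$-invariant, and
$\Omega=\Lambda\backslash G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.C}]
By Lemma~\ref{l.descend}, $\cZ^\infty(f)/\cZ_c^\infty(f)$ embeds in the group
of affine maps commuting with $A$. The translations in this group are finite in
number, and the linear parts are units of the number field $\mathbb Q[L]$.

If the first alternative fails, then some $g\in\cZ^\infty(f)$ has a linear part
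that is multiplicatively independent of $L$. Every non-zero subalgebra of a
number field is a field, so it acts faithfully on each of its non-zero modules.
Hence every finite index subgroup of $\ZZ^2=\langle f,g\rangle$ acts faithfully
on each of its non-trivial quotient tori. So the base action has no rank-one
factor, and Theorem~\ref{t.A} applies.
\end{proof}

\subsection{The nilmanifold case: accessibility is automatic}

\begin{proof}[Proof of Theorem~\ref{t.B}]
Here $H=G_0/C_0$ and $\dim C_0=c$. By the homotopy lifting property, there is a
continuous map $q:M\to M$ with $P\circ q=h$. Let $G$ and $X$ be as in
Theorem~\ref{t.structure}. Since $G$ is simply connected, there is a unique
continuous map $\xi:X\times G\to G_0$ with $\xi(x,e)=e$ and
$$q(xg)=q(x)\,\xi(x,g).$$
It satisfies $\xi(x,gg')=\xi(x,g)\,\xi(xg,g')$, and the image of $\xi(x,g)$ in
$H$ is $\pi(g)$.

Let $\mu'$ be a $G$-ergodic probability on $X$. For fixed $g$, the values
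$\xi(x,g)$ lie in one coset of $C_0\cong\RR^c$, which is an affine space. Let
$B(g)$ be their barycenter with respect to $\mu'$. Since $C_0$ is central and
$\mu'$ is invariant, $B:G\to G_0$ is a continuous homomorphism that lifts
$\pi$. As $C_0\subset[G_0,G_0]$, the image of $B$ maps onto the abelianization
of $G_0$. So $B$ is surjective, and $B(K)=C_0$.

Let $K_x$ be the identity component of the stabilizer of $x$ in $G$. As before,
it lies in the central subgroup $K$, so it is constant along orbits. By
ergodicity it equals a fixed subgroup $K'$ for $\mu'$-almost every $x$. For
such $x$ and $g\in K'$ we have $\xi(x,g)=e$. Hence $B(K')=\{e\}$, and
$\dim K/K'\ge c$.

So $\mu'$-almost every orbit is the image of a manifold of dimension at least
$\dim H+c=\dim M$ under a continuous injection. By invariance of domain, it is
open in $M$. There are only countably many open orbits, so one of them carries
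$\mu'$. A homogeneous space of a nilpotent Lie group with a finite invariant
measure is compact \cite[Theorem 2.1]{Ra}. This orbit is thus open and closed,
and equals $M$.

Hence $f$ is accessible, and Theorem~\ref{t.A} conjugates $\alpha$ to an affine
action on a nilmanifold $\Lambda\backslash G$ diffeomorphic to $M$. Then
$\Lambda\cong\Gamma_0$, and by Malcev's theorem \cite[Chapter II]{Ra} this
nilmanifold is affinely isomorphic to $\Gamma_0\backslash G_0$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{l.bootstrap}}\label{s.appendix}

\begin{proof}[Proof of Lemma~\ref{l.bootstrap}]
By Poincar\'e recurrence, for almost every $x$ there is $\e>0$ such that
$\Upsilon_{f^n(x)}$ is smooth on the $\e$-ball for infinitely many $n$. Since
\begin{equation}\label{e.iterate}
\Upsilon_x=\Theta^n\circ\Upsilon_{f^n(x)}\circ L^n,
\end{equation}
the map $\Upsilon_x$ is smooth on all of $\fv$ for almost every $x$.

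Let $\Lambda_0\ge1$ bound $\|D\Theta\|$, and fix $m\ge2$ so large that
$\|L\|^m\Lambda_0\le1/4$. Let $B_\delta\subset\fv$ be the ball of radius
$\delta$. Let $\varpi>0$ be a bound for the oscillation of all the $\Upsilon_x$
on $B_\delta$. By uniform continuity, $\varpi$ is as small as we wish when
$\delta$ is small. Put
$$Q(x)=\sup_{B_\delta}\|D^m\Upsilon_x\|,$$
which is finite almost everywhere. For $0<i<m$, the Landau--Kolmogorov
inequality gives
\begin{equation}\label{e.interp}
\sup_{B_\delta}\|D^i\Upsilon_x\|\le
C_m\,\varpi^{1-i/m}\big(Q(x)+\varpi\delta^{-m}\big)^{i/m},
\end{equation}
where $C_m$ does not depend on $\delta$.

By the chain rule, $D^m(\Theta\circ\Upsilon_x)$ is the sum of
$D\Theta\cdot D^m\Upsilon_x$ and of terms bounded by constant multiples of
$\prod_{l=1}^\ell\|D^{i_l}\Upsilon_x\|$, where $\ell\ge2$ and $\sum i_l=m$. By
\eqref{e.interp}, each such product is at most a constant times
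$\varpi^{\ell-1}(Q(x)+\varpi\delta^{-m})$. So for $\delta$ small enough,
$$\sup_{B_\delta}\|D^m(\Theta\circ\Upsilon_x)\|\le2\Lambda_0Q(x)+C',$$
with $C'$ independent of $x$. Since $L(B_\delta)\subset B_\delta$, the
functional equation yields
$$Q(x)\le\tfrac12Q(f(x))+C',\qquad\text{hence}\qquad
Q(x)\le2^{-n}Q(f^n(x))+2C'.$$
By recurrence, $\liminf Q(f^n(x))<\infty$ for almost every $x$. Thus $Q\le2C'$
almost everywhere.

By \eqref{e.interp} and \eqref{e.iterate}, the $C^m$ norms of the $\Upsilon_x$
on any given ball are bounded uniformly over a set of full measure. This set is
dense in $X$, and $m$ can be taken arbitrarily large. The Arzel\`a--Ascoli
theorem and the continuity of $x\mapsto\Upsilon_x$ give the conclusion.
\end{proof}

\end{document}
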